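\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\ev}{ev}

\title{Albertson's conjecture and the Crossing Lemma via rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cro(G)$ denote the crossing number of a graph $G$. Albertson (2007) conjectured that $\cro(G)\ge\cro(K_r)$ whenever $G$ has chromatic number at least $r$. Earlier work verified this for small values of $r$, and for graphs whose order lies in certain ranges.

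We place the vertices of $G$ at generic points of the moment curve in $\R^d$, $d\ge3$, and show that $\cro(G)$ is at least $\binom{d-1}2$ times the dimension of the space of self-stresses of the resulting framework. In particular, a graph with $n\ge d$ vertices and $m$ edges has $\cro(G)\ge\binom{d-1}2\bigl(m-dn+\binom{d+1}2\bigr)$. From this we deduce Albertson's conjecture for every $r$.

The same inequality raises the asymptotic constant in the Crossing Lemma from $1/27.48$ to $2/27$. It also determines the crossing number of a complete graph of even order minus a matching, as conjectured by Mohar.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}
\label{sec:intro}

\subsection*{Introduction}

The \emph{crossing number} $\cro(G)$ of a graph $G$ is the least number of crossings in a drawing of $G$ in the plane. (All our graphs are finite and simple, and $n$ and $m$ denote their numbers of vertices and edges.) For the complete graph, the classical drawings of \cite{HH,BlKo} show that
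\begin{equation}\label{eq:hill}
\cro(K_r)\le H(r):=\frac14\left\lfloor\frac r2\right\rfloor\left\lfloor\frac{r-1}2\right\rfloor\left\lfloor\frac{r-2}2\right\rfloor\left\lfloor\frac{r-3}2\right\rfloor .
\end{equation}
That equality holds is the Harary--Hill conjecture. A proof of it, and one of Zarankiewicz's conjecture for complete bipartite graphs, were announced by OpenAI in September 2026 \cite{OAI1,OAI2}.

The Four Color Theorem says that a graph that needs five colors has at least as many crossings as $K_5$. In 2007 Albertson proposed that the same happens for any number of colors (see \cite{ACF}).

\begin{conjecture}[Albertson]
\label{conj:albertson}
If $G$ has chromatic number at least $r$, then $\cro(G)\ge\cro(K_r)$.
\end{conjecture}

The case $r=6$ is due to Oporowski and Zhao \cite{OZ}. The conjecture was then proved for $r\le12$ by Albertson, Cranston and Fox \cite{ACF}, for $r\le16$ by Bar\'at and T\'oth \cite{BT}, for $r\le18$ by Ackerman \cite{Ackerman}, and for $r\le24$ by Cranston \cite{Cranston}. For large $r$, Fox, Pach and Suk \cite{FPS} proved it for graphs with at most $(1.64-o(1))r$ vertices, and a minimal counterexample has fewer than $2.82r$ vertices \cite{Cranston}. As far as we know, it was open for all but finitely many $r$.

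\begin{remark}
Progress on Conjecture~\ref{conj:albertson} has gone hand in hand with progress on the \emph{Crossing Lemma} \cite{ACNS,Leighton}. This is the inequality $\cro(G)\ge c\,m^3/n^2$, valid when $m/n$ is large enough. The constant $c=1/64$ of the textbook proof was improved to $1/33.75$ in \cite{PT}, to $1/31.1$ in \cite{PRTT}, to $1/29$ in \cite{Ackerman}, and to $1/27.48$ by B\"ungener and Kaufmann \cite{BuKa}. Each of these improvements combines a study of drawings with few crossings per edge with random sampling.

In the range $n\ll m\ll n^2$ the minimum of $\cro(G)\,n^2/m^3$ has a limit \cite{PST}, the \emph{midrange crossing constant}. It is at most $8/(9\pi^2)\approx0.0901$ \cite{PT,PRTT}, while $1/27.48\approx0.0364$.
\end{remark}

In this paper we approach both problems through rigidity theory. Our starting point is the work of Crespo Ruiz and Santos \cite{CS} on multiassociahedra. They study graphs on a convex polygon with no $k+1$ mutually crossing edges by regarding the edges as rows of a rigidity matrix, with the vertices placed along the moment curve. In that setting a restriction on crossings is expected to show up as linear independence of the rows. We use the same matrix for arbitrary drawings, and prove that each linear dependence has a definite cost in crossings.

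\subsection*{Summary of methods and results}

Our first result settles the conjecture. For $r\ge 11$ it also covers list colorings.

\begin{theorem}
\label{thm:albertson}
\begin{enumerate}
\item Conjecture~\ref{conj:albertson} holds for every $r$.
\item If $r\ge11$, and $G$ has list chromatic number at least $r$ and does not contain $K_r$, then $\cro(G)>H(r)$.
\end{enumerate}
\end{theorem}

For $r\le10$ we rely on the known cases, which include the Four Color Theorem. For $r\ge11$ the proof uses neither those cases nor \cite{OAI1}.

Our second result more than doubles the asymptotic constant in the Crossing Lemma.

\begin{theorem}
\label{thm:lemma}
Every graph with $m\ge3n$ satisfies
\[
\cro(G)\ \ge\ \frac{m(m-3n)(2m-3n)}{27\,n^2}.
\]
In particular, the midrange crossing constant is at least $2/27\approx0.0741$.
\end{theorem}

This is stronger than the bound $m^3/(27.48\,n^2)$ as soon as $m\ge8n$. It does not reach $8/(9\pi^2)$, and the exact constant remains open. At the other end of the range of densities our method gives exact values. The equality below was conjectured by Mohar \cite{Mohar}, who found the corresponding drawings.

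\begin{theorem}
\label{thm:mohar}
Let $s\ge3$ and let $G$ be obtained from $K_{2s}$ by deleting $j$ edges. Then $\cro(G)\ge H(2s)-j\binom{s-1}2$, with equality if the deleted edges form a matching.
\end{theorem}

\medskip

The three theorems come from a single inequality. Give each vertex $v$ a generic parameter $t_v$ and place it at $(t_v,t_v^2,\dots,t_v^d)\in\R^d$. Let $\sigma_d(G)$ be the dimension of the space of self-stresses of this framework. In the language of \cite{CS}, it is the corank of $G$ in the \emph{generic polynomial rigidity matroid} $\PP_d(n)$; see Section~\ref{sec:rigidity}.

\begin{theorem}
\label{thm:main}
For every graph $G$ and every $d\ge3$,
\[
\cro(G)\ \ge\ \binom{d-1}2\,\sigma_d(G).
\]
\end{theorem}

Since the rank of the rigidity matrix is at most $dn-\binom{d+1}2$ (Lemma~\ref{lemma:stress}), we get:

\begin{corollary}
\label{coro:count}
For every graph $G$ and every $d$ with $3\le d\le n$,
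\[
\cro(G)\ \ge\ \binom{d-1}2\left(m-dn+\binom{d+1}2\right).
\]
\end{corollary}

For $d=3$ this is the bound $m-3n+6$ that follows from Euler's formula. For $G=K_n$ and $d=\lceil n/2\rceil$ the right-hand side equals $H(n)$.

\begin{remark}
The last observation recovers the theorem of \cite{OAI1}, which together with \cite{OAI2} is the closest earlier result we know of. For $K_n$, the vector space used below is in effect a space of polynomials in four variables of dimension $H(n)$. We have not compared our argument with those in \cite{OAI1,OAI2}, and we claim no priority for complete graphs or for any device that the proofs may share. Our contribution is the inequality for arbitrary graphs, whose self-stresses have no explicit description, and its consequences.
\end{remark}

The proof of Theorem~\ref{thm:main} has three parts. We tensor the space of self-stresses with a space of symmetric polynomials of dimension $\binom{d-1}2$, and evaluate the result at the \emph{ordered} pairs of crossing edges. The target has dimension at most $2\cro(G)$.
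\begin{enumerate}
\item First, the image of this map is isotropic for a nondegenerate bilinear form, so it fills at most half of the target. The reason is that two closed curves in the plane have intersection number zero, as in the van Kampen--Tutte theory of crossing numbers \cite{Tutte}.
\item Then, given an element of the kernel, we differentiate with respect to one parameter $t_v$. This produces a quadratic identity that involves only the edges at $v$. Differentiating in generic parameters to isolate a face is an idea from the anisotropy theorem of Papadakis and Petrotou \cite{PaPe}, which was carried out on the moment curve in \cite{AHKKS}. Those works are in positive characteristic, while we work over $\R$.
\item Finally, we specialize the parameters so that the neighbors of $v$ appear along the moment curve in the order in which their edges leave $v$ in the drawing. The quadratic form becomes definite, and an induction on the degree shows that the kernel is zero. Each vertex gets its own specialization, so these orders need not be compatible.
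\end{enumerate}

\subsection*{Structure of the paper}

Section~\ref{sec:prelim} collects what we need about drawings, polynomial rigidity and color-critical graphs.

Section~\ref{sec:obstructions} proves Theorem~\ref{thm:main}. The evaluation map is defined in Section~\ref{sec:evaluation}, the definiteness statement is Lemma~\ref{lemma:definite} in Section~\ref{sec:definite}, and injectivity is proved in Section~\ref{sec:injective}.

Section~\ref{sec:consequences} derives Theorems~\ref{thm:albertson}, \ref{thm:lemma} and~\ref{thm:mohar}, together with better constants for the Szemer\'edi--Trotter theorem and for $k$-planar graphs.

\section{Preliminaries and background}
\label{sec:prelim}

Throughout, $G=(V,E)$ is a graph and $\F:=\R(t_v:v\in V)$ is the field of rational functions in one indeterminate for each vertex.

\subsection{Drawings and signed crossings}
\label{sec:drawings}

In a drawing, edges are simple polygonal arcs whose interiors avoid the vertices. The interiors meet in finitely many points, each a transversal crossing of exactly two edges. It is standard that in a drawing with $\cro(G)$ crossings no two edges with a common vertex cross \cite{Schaefer}. \emph{In Sections~\ref{sec:prelim} and~\ref{sec:obstructions} we fix such a drawing}, and a reference orientation of each edge.

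For oriented edges $e\ne f$, let $\eps(e,f)$ be the sum of the signs of their crossings. A crossing is positive if the directions of $e$ and $f$, in this order, form a positive basis. We put $\eps(e,e)=0$ and
\[
X:=\{(e,f)\in E\times E:\ \eps(e,f)\ne0\}.
\]
The set $X$ is closed under exchanging $e$ and $f$, the two edges of a pair in $X$ have no common vertex, and
\begin{equation}\label{eq:X}
|X|\le2\cro(G).
\end{equation}

For each vertex $v$, list the edges at $v$ counterclockwise, starting anywhere. This gives a linear order $<_v$ on the set $N(v)$ of neighbors of $v$. Let $\eps_v(b,c)$ be $1$, $0$ or $-1$ according to whether $b<_vc$, $b=c$ or $c<_vb$.

\begin{definition}[Cycles and double cycles]
A \emph{chain} is an $\F$-valued function $z$ on oriented edges with $z(ab)=-z(ba)$. It is a \emph{cycle} if $\sum_{b\in N(a)}z(ab)=0$ for every vertex $a$. A \emph{double cycle} is a function $W(e,f)$ of two oriented edges that is a cycle in each argument when the other is fixed.
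\end{definition}

Double cycles form the tensor square of the space of cycles. The following identity is classical (compare \cite{Tutte}).

\begin{lemma}
\label{lemma:intersection}
Every double cycle $W$ satisfies
\[
\sum_{(e,f)\in X}\eps(e,f)\,W(e,f)\ +\ \frac12\sum_{v\in V}\ \sum_{b,c\in N(v)}\eps_v(b,c)\,W(vb,vc)\ =\ 0 .
\]
\end{lemma}

\begin{proof}
By linearity we can assume $W(e,f)=z(e)z'(f)$, where $z$ and $z'$ are the $\{0,\pm1\}$-valued chains of two oriented simple cycles of $G$. Choose a small disc around each vertex, inside which the edges are radii. Let $\gamma$ be the closed curve that follows $z$ outside the discs and traverses the discs along chords. Define $\gamma'$ from $z'$ in the same way, after displacing each edge slightly to the left of its reference orientation.

The signed intersection number of $\gamma$ and $\gamma'$ is zero, and the intersections outside the discs add up to the first sum in the statement.

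Let $p_b$ and $p'_b$ be the points where the edge $vb$ and its displaced copy meet the boundary of the disc at $v$. Order these points counterclockwise, compatibly with $<_v$. Inspecting the possible orders of the four endpoints of two chords shows that this disc contributes
\[
\frac12\sum_{b,c\in N(v)}\pm\, z(vb)\,z'(vc),
\]
with a plus sign exactly when $p_b$ precedes $p'_c$. For $b\ne c$ this sign is $\eps_v(b,c)$. For $b=c$ it is plus at the tail of the edge and minus at its head. Since $z(vb)z'(vb)=z(bv)z'(bv)$, the terms with $b=c$ cancel in the sum over $v$.
\end{proof}

\subsection{Polynomial rigidity}
\label{sec:rigidity}

Let $p_v:=(1,t_v,\dots,t_v^{d-1})\in\F^d$. The \emph{polynomial $d$-rigidity matrix} $P_d(\bt)$ of \cite{CS} has a block of $d$ columns for each vertex. The row of an edge $ab$ has $p_b$ in the block of $a$, $-p_a$ in the block of $b$, and zeros elsewhere.

\begin{definition}[Self-stresses]
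A \emph{$d$-stress} of $G$ is a linear dependence among the rows of $P_d(\bt)$ indexed by $E$. That is, it is a chain $z$ with
\begin{equation}\label{eq:stress}
\sum_{b\in N(a)}t_b^{\,j}\,z(ab)=0\qquad\text{for all } a\in V\text{ and }0\le j<d.
\end{equation}
We denote by $Z_d(G)$ the space of $d$-stresses, and put $\sigma_d(G):=\dim_\F Z_d(G)$.
\end{definition}

By definition, $P_d(\bt)$ is a matrix of Kalai's hyperconnectivity \cite{Kalai}. Crespo Ruiz and Santos \cite{CSmoment} proved that, for distinct real parameters, its rows define the same matroid as bar-and-joint rigidity at the points $(t_v,\dots,t_v^d)$ and as cofactor rigidity \cite{Whiteley} at the points $(t_v,t_v^2)$. This justifies the description of $\sigma_d(G)$ in the introduction. Our proofs use only \eqref{eq:stress}.

For an integer $h$, let $\SSS_h\subset\F[x,y]$ be the space of symmetric polynomials of degree at most $h$ in each variable. It is zero for $h<0$ and has dimension $\binom{h+2}2$ otherwise. For a symmetric polynomial $q$ and an edge $e=ab$ we write $q(e):=q(t_a,t_b)$, which does not depend on the orientation of $e$.

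\begin{lemma}
\label{lemma:stress}
\begin{enumerate}
\item $\sigma_d(G)\ge m-dn$. If $n\ge d$, then $\sigma_d(G)\ge m-dn+\binom{d+1}2$.
\item If $z\in Z_d(G)$ and $q\in\SSS_{d-1}$, then $e\mapsto z(e)\,q(e)$ is a cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $Z_d(G)$ is the kernel of the map sending a chain $z$ to the $n$ vectors $u_a=\sum_bz(ab)\,p_b\in\F^d$. This gives the first bound. By antisymmetry of $z$ we have $\sum_a(p_a\otimes u_a+u_a\otimes p_a)=0$. If $n\ge d$ then the $p_a$ span $\F^d$, so these are $\binom{d+1}2$ independent linear conditions on $(u_a)_{a\in V}$. This gives the second bound.

For part (2), fix $a$, expand $q(t_a,t_b)$ in powers of $t_b$, and apply \eqref{eq:stress}.
\end{proof}

Part (2) is the reason for working along the moment curve: there, stresses can be multiplied by polynomials. One polynomial will appear throughout. For an edge $e=ab$, put
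\[
\rho_e(x,y):=(x-t_a)(x-t_b)(y-t_a)(y-t_b)\in\SSS_2 .
\]
Then $\rho_e(f)=\rho_f(e)$, and this is zero if and only if $e$ and $f$ have a common vertex.

\subsection{Critical graphs}
\label{sec:critical}

Let $L$ assign a list of colors to each vertex. A graph is \emph{$L$-critical} if it has no proper coloring from the lists, but all its proper subgraphs have one. If all lists have size $r-1$, an $L$-critical graph has minimum degree at least $r-1$. We need the following edge bound, due to Dirac when all the lists are equal.

\begin{theorem}[Dirac \cite{Dirac}, Kostochka--Stiebitz \cite{KS}]
\label{thm:dirac}
Let $r\ge4$ and let $G$ be $L$-critical, where all lists have size $r-1$. If $G$ does not contain $K_r$, then $2m\ge(r-1)n+r-3$.
\end{theorem}

\section{Stresses as obstructions to drawings with few crossings}
\label{sec:obstructions}

In this section we fix $d\ge3$ and prove Theorem~\ref{thm:main}.

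\subsection{Evaluating stresses at crossings}
\label{sec:evaluation}

\begin{definition}[Evaluation map]
Let $\TT_h:=Z_d(G)\otimes_\F\SSS_h$. An element $F\in\TT_h$ is a family of polynomials $F_{ab}\in\SSS_h$, one for each oriented edge, with $F_{ab}=-F_{ba}$ and
\begin{equation}\label{eq:T}
\sum_{b\in N(a)}t_b^{\,j}\,F_{ab}(x,y)=0\qquad\text{for all } a\in V\text{ and }0\le j<d.
\end{equation}
Using the reference orientations, we define
\[
\ev:\TT_h\to\F^X,\qquad \ev(F):=\bigl(F_e(f)\bigr)_{(e,f)\in X}.
\]
\end{definition}

\begin{proposition}
\label{prop:isotropic}
If $h\le d-3$, the image of $\ev$ has dimension at most $|X|/2$.
\end{proposition}

\begin{proof}
Consider the bilinear form on $\F^X$ given by
\[
\langle u,u'\rangle:=\sum_{(e,f)\in X}\eps(e,f)\,\rho_e(f)\,u(e,f)\,u'(f,e).
\]
It is nondegenerate, because $\eps(e,f)\rho_e(f)\ne0$ for $(e,f)\in X$. So it is enough to show that $\langle\ev(F),\ev(F')\rangle=0$ for all $F,F'\in\TT_h$. By bilinearity we can take $F=z\otimes q$ and $F'=z'\otimes q'$. Let
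\[
W(e,f):=\rho_e(f)\,F_e(f)\,F'_f(e)=z(e)\,z'(f)\,q(f)\,q'(e)\,\rho_f(e).
\]
For fixed $f$, the polynomial $q'\rho_f$ lies in $\SSS_{h+2}\subset\SSS_{d-1}$, so $W$ is a cycle in $e$ by Lemma~\ref{lemma:stress}(2). In the same way it is a cycle in $f$. Since $W$ vanishes on pairs of edges with a common vertex, Lemma~\ref{lemma:intersection} says precisely that $\langle\ev(F),\ev(F')\rangle=0$.
\end{proof}

\subsection{A definite quadratic form}
\label{sec:definite}

The next lemma is about real polynomials, and does not involve the graph. For $h=0$ it is the familiar fact that the kernel $|x-y|$ is negative definite on weights of total mass zero.

\begin{lemma}
\label{lemma:definite}
Let $\tau_1<\dots<\tau_N$ be real numbers. Let $g_1,\dots,g_N\in\R[y]$ have degree at most $h$ and satisfy $\sum_b\tau_b^{\,j}g_b=0$ for $0\le j\le h$. Then
\[
Q:=\sum_{b<c}(\tau_c-\tau_b)\,g_b(\tau_c)\,g_c(\tau_b)\ \le\ 0,
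\]
with equality only if all the $g_b$ are zero.
\end{lemma}

\begin{proof}
Expand each polynomial both at the origin and at its own point:
\[
g_b(y)=\sum_{i=0}^h\beta_{bi}\,y^i=\sum_{j=0}^h\alpha_{bj}\,(y-\tau_b)^j,
\qquad
\alpha_{bj}=\sum_{i=j}^h\binom ij\beta_{bi}\,\tau_b^{\,i-j}.
\]
The hypothesis says that $\sum_b\beta_{bi}\,\pi(\tau_b)=0$ for every $i$ and every polynomial $\pi$ of degree at most $h$. Hence $\sum_b\alpha_{bj}\,\pi(\tau_b)=0$ whenever $\deg\pi\le j$. In particular, $\sum_b\alpha_{bj}(s-\tau_b)^j=0$ for all $s\in\R$.

It follows that, for $s\notin\{\tau_1,\dots,\tau_N\}$, the following two expressions define the same function:
\[
A_j(s):=\sum_{b:\,\tau_b<s}\alpha_{bj}\frac{(s-\tau_b)^j}{j!}
=-(-1)^j\sum_{c:\,\tau_c>s}\alpha_{cj}\frac{(\tau_c-s)^j}{j!}.
\]
This function is piecewise polynomial and vanishes outside $[\tau_1,\tau_N]$. Use the first expression for $A_j$ and the second for $A_l$. Euler's beta integral gives
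\begin{align*}
\int_\R A_j(s)A_l(s)\,ds
&=-(-1)^l\sum_{b<c}\alpha_{bj}\alpha_{cl}\int_{\tau_b}^{\tau_c}\frac{(s-\tau_b)^j(\tau_c-s)^l}{j!\,l!}\,ds\\
&=-(-1)^l\sum_{b<c}\alpha_{bj}\alpha_{cl}\frac{(\tau_c-\tau_b)^{j+l+1}}{(j+l+1)!}.
\end{align*}
On the other hand, substituting the expansions of $g_b$ and $g_c$ in $Q$ gives
\[
Q=\sum_{j,l=0}^h(-1)^l\sum_{b<c}\alpha_{bj}\alpha_{cl}\,(\tau_c-\tau_b)^{j+l+1}.
\]
Since $(j+l+1)!=\int_0^\infty u^{j+l+1}e^{-u}\,du$, we conclude that
\begin{align*}
Q&=-\sum_{j,l=0}^h(j+l+1)!\int_\R A_j(s)A_l(s)\,ds\\
&=-\int_\R\int_0^\infty\Bigl(\sum_{j=0}^hA_j(s)\,u^j\Bigr)^2u\,e^{-u}\,du\,ds\ \le\ 0 .
\end{align*}

If $Q=0$, then every $A_j$ vanishes almost everywhere. This forces all $\alpha_{bj}$ to be zero. Indeed, if $b$ were the first index with $\alpha_{bj}\ne0$, then $A_j$ would be nonzero immediately to the right of $\tau_b$.
\end{proof}

\subsection{The evaluation map is injective}
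\label{sec:injective}

We first show that an element of the kernel satisfies a separate identity at each vertex. This is where it matters that the $t_v$ are indeterminates.

\begin{lemma}[Localization]
\label{lemma:local}
Let $0\le h\le d-3$ and let $F\in\TT_h$ have $\ev(F)=0$. Fix a vertex $v$ and put
\[
g_b(y):=(t_v-t_b)\,F_{vb}(t_v,y),\qquad b\in N(v).
\]
Then
\begin{equation}\label{eq:local}
\sum_{b<_vc}(t_c-t_b)\,g_b(t_c)\,g_c(t_b)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\partial$ be the derivation $\partial/\partial t_v$ of $\F$, extended to $\F[x,y]$ by $\partial x=\partial y=0$. It maps each space $\SSS_k$ to itself. In an expression such as $(\partial q)(e)$ we differentiate first, and only then substitute the parameters of $e$ for $x$ and $y$.

Let $(q_i)_i$ be a basis of $\SSS_h$ consisting of polynomials with real coefficients. Write $F_e=\sum_iz_i(e)\,q_i$, with $z_i\in Z_d(G)$. For each $i$ and each oriented edge $f$, define
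\[
\Phi_{i,f}(x,y):=q_i(f)\,\rho_f(x,y)\,F_f(x,y)\in\SSS_{h+2},
\]
and let
\[
W(e,f):=\sum_iz_i(e)\,(\partial\Phi_{i,f})(e).
\]

We claim that $W$ is a double cycle. For fixed $f$ this follows from Lemma~\ref{lemma:stress}(2), since $\partial\Phi_{i,f}\in\SSS_{h+2}\subset\SSS_{d-1}$. To check it in the other argument, note that $q_i(f)\rho_f(x,y)$ is a symmetric polynomial in the two parameters of $f$, of degree at most $h+2\le d-1$ in each, with coefficients in $\R[x,y]$. Also, each coefficient of $F_f(x,y)$ is a $d$-stress as a function of $f$. By Lemma~\ref{lemma:stress}(2), each coefficient of $\Phi_{i,f}(x,y)$ is then a cycle as a function of $f$. The equations defining cycles have constant coefficients, so the same holds for $\partial\Phi_{i,f}$. This proves the claim.

By the Leibniz rule and the equality $\sum_iz_i(e)q_i(f)=F_e(f)$,
\begin{equation}\label{eq:leibniz}
\begin{split}
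W(e,f)={}&\Bigl(\sum_iz_i(e)\,\partial\bigl(q_i(f)\bigr)\Bigr)\rho_f(e)\,F_f(e)\\
&+F_e(f)\,\rho_f(e)\,(\partial F_f)(e)\\
&+F_e(f)\,(\partial\rho_f)(e)\,F_f(e).
\end{split}
\end{equation}
We now compute the values of $W$ that appear in Lemma~\ref{lemma:intersection}.
\begin{itemize}
\item If $(e,f)\in X$, then also $(f,e)\in X$. Hence $F_e(f)=F_f(e)=0$ and $W(e,f)=0$.

\item Suppose that $e\ne f$ have a common vertex $w$. Then $\rho_f(e)=0$, so only the last term of \eqref{eq:leibniz} survives. We have $\partial\rho_f=0$ unless $v\in f$, and if $f$ has endpoints $v$ and $c$ then
\[
\partial\rho_f=(x-t_c)(y-t_c)(2t_v-x-y).
\]
If $w\ne v$ and $v\in f$, then $c=w$ is an endpoint of $e$, and this polynomial vanishes at $e$. So $W(e,f)=0$ whenever $w\ne v$.

\item Finally, let $e=vb$ and $f=vc$ with $b\ne c$. Then
\[
(\partial\rho_f)(e)=(t_v-t_c)(t_b-t_c)(t_v-t_b),
\]
so that $W(vb,vc)=(t_b-t_c)\,g_b(t_c)\,g_c(t_b)$.
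\end{itemize}
Lemma~\ref{lemma:intersection} thus reduces to
\[
\frac12\sum_{b,c\in N(v)}\eps_v(b,c)\,(t_b-t_c)\,g_b(t_c)\,g_c(t_b)=0,
\]
which is \eqref{eq:local} up to sign.
\end{proof}

\begin{corollary}
\label{coro:divisible}
Let $0\le h\le d-3$ and let $F\in\TT_h$ have $\ev(F)=0$. Then $\rho_e$ divides $F_e$ for every edge $e$.
\end{corollary}

\begin{proof}
Multiplying $F$ by a nonzero element of $\F$, we can assume that all its coefficients are polynomials in the parameters. Fix $v$ and let the $g_b$ be as in Lemma~\ref{lemma:local}. They have degree at most $h$ in $y$. Since $h+1<d$, Equation~\eqref{eq:T} gives
\begin{equation}\label{eq:moments}
\sum_{b\in N(v)}t_b^{\,j}\,g_b=0\qquad\text{for }0\le j\le h.
\end{equation}

Equations \eqref{eq:local} and \eqref{eq:moments} are polynomial identities, so they hold for all real values of the parameters. Let $U_v\subset\R^V$ be the nonempty open set on which $t_b<t_c$ whenever $b<_vc$. At each point of $U_v$, Lemma~\ref{lemma:definite} implies that all the $g_b$ are zero. Their coefficients are therefore polynomials vanishing on an open set, and $g_b=0$ in $\F[y]$. That is, $x-t_v$ divides $F_{vb}(x,y)$.

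This holds for every $v$. Hence $F_{ab}=-F_{ba}$ is divisible by $x-t_a$ and by $x-t_b$. Being symmetric, it is also divisible by $y-t_a$ and $y-t_b$. These four factors are pairwise coprime in $\F[x,y]$, and their product is $\rho_{ab}$.
\end{proof}

Dividing by $\rho_e$ does not destroy the stress equations:

\begin{lemma}[Descent]
\label{lemma:descent}
Let $h\le d-3$ and let $F\in\TT_h$ be such that $F_e=\rho_eF'_e$, with $F'_e\in\F[x,y]$, for every oriented edge $e$. Then $F'\in\TT_{h-2}$.
\end{lemma}

\begin{proof}
Clearly $F'_{ab}=-F'_{ba}\in\SSS_{h-2}$, so we only need to check \eqref{eq:T}. Fix $a$. Cancelling $(x-t_a)(y-t_a)$ in the equations for $F$ gives
\[
\sum_{b\in N(a)}t_b^{\,j}\,(x-t_b)(y-t_b)\,F'_{ab}=0\qquad\text{for }0\le j<d.
\]
In terms of $M_j:=\sum_bt_b^{\,j}(y-t_b)F'_{ab}$, this reads $M_{j+1}=xM_j$ for $0\le j<d$. Thus $M_d=x^dM_0$. But $M_d$ has degree less than $d$ in $x$, so $M_0=0$, and hence $M_j=0$ for all $j\le d$.

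Now let $M'_j:=\sum_bt_b^{\,j}F'_{ab}$. We have just shown that $M'_{j+1}=yM'_j$ for $0\le j<d$. The same argument with the degree in $y$ gives $M'_j=0$ for all $j\le d$.
\end{proof}

\begin{proposition}
\label{prop:injective}
For every $h\le d-3$, the map $\ev:\TT_h\to\F^X$ is injective.
\end{proposition}

\begin{proof}
We use induction on $h$. For $h<0$ we have $\TT_h=0$. Let $h\ge0$ and $\ev(F)=0$. By Corollary~\ref{coro:divisible} and Lemma~\ref{lemma:descent}, $F_e=\rho_eF'_e$ for some $F'\in\TT_{h-2}$. Since $\rho_e(f)\ne0$ for $(e,f)\in X$, we have $\ev(F')=0$. The inductive hypothesis gives $F'=0$, so $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $h=d-3$. By Propositions~\ref{prop:injective} and~\ref{prop:isotropic}, and by \eqref{eq:X},
\[
\binom{d-1}2\sigma_d(G)=\dim\TT_{d-3}=\dim\ev(\TT_{d-3})\le\frac{|X|}2\le\cro(G).\qedhere
\]
\end{proof}

Corollary~\ref{coro:count} now follows from Lemma~\ref{lemma:stress}(1).

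\begin{remark}
Three comments on the scope of the theorem:
\begin{enumerate}
\item Generic positions maximize the rank of a rigidity matrix. So, by the result of \cite{CSmoment} recalled above, Theorem~\ref{thm:main} remains true if $\sigma_d(G)$ is replaced by the corank of $G$ in the generic $d$-dimensional bar-and-joint, cofactor or hyperconnectivity matroid. For planar graphs and $d=3$, the bar-and-joint version is Gluck's theorem \cite{Gluck}.
\item The parameters cannot be taken to be arbitrary distinct numbers. The graph of the octahedron is planar, but with a suitable labelling it has a $3$-stress at the parameters $(1,3,4,6,7,9)$. This is the Morgan--Scott obstruction, in the form given in \cite{CS}.
\item Minimality of the drawing was used only in \eqref{eq:X} and to exclude crossings between adjacent edges. Hence, in any drawing without such crossings, at least $\binom{d-1}2\sigma_d(G)$ unordered \emph{pairs} of edges have nonzero algebraic crossing number.
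\end{enumerate}
\end{remark}

\section{Consequences for crossing numbers}
\label{sec:consequences}

We will use that
\[
H(2s+1)=\binom s2^2,\qquad H(2s)=\binom s2\binom{s-1}2 .
\]

\subsection{Albertson's conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:albertson}]
We start with part (2). There is an assignment $L$ of lists of size $r-1$ from which $G$ cannot be colored. Passing to a subgraph does not increase the crossing number, so we can assume that $G$ is $L$-critical. Then $G$ has minimum degree at least $r-1$ and is not $K_r$, so $n\ge r+1$. Theorem~\ref{thm:dirac} gives $2m\ge(r-1)n+r-3$. We distinguish two cases.
\begin{itemize}
\item If $r=2s+1$, with $s\ge5$, then $m-sn\ge s-1$. Corollary~\ref{coro:count} with $d=s$ gives
\begin{align*}
\cro(G)&\ge\binom{s-1}2\left(\binom{s+1}2+s-1\right)\\
&=H(r)+\frac{(s-1)(s^2-4s+2)}2>H(r).
\end{align*}
\item If $r=2s$, with $s\ge6$, then $m-(s-1)n\ge(n+2s-3)/2\ge2s-1$. Corollary~\ref{coro:count} with $d=s-1$ gives
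\begin{align*}
\cro(G)&\ge\binom{s-2}2\left(\binom s2+2s-1\right)\\
&=H(r)+\frac{(s-2)(s^2-6s+3)}2>H(r).
\end{align*}
\end{itemize}

We now prove part (1). For $r\le4$ it is trivial, for $r=5$ it is the Four Color Theorem, and for $6\le r\le10$ it is proved in \cite{OZ,ACF}. Let $r\ge11$. If $G$ contains $K_r$ there is nothing to prove. Otherwise, since the list chromatic number is at least the chromatic number, part (2) and \eqref{eq:hill} give $\cro(G)>H(r)\ge\cro(K_r)$.
\end{proof}

The proof shows more: an $r$-chromatic graph without $K_r$ has crossing number at least $H(r)+(1/16-o(1))\,r^3$.

\subsection{The Crossing Lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lemma}]
Let $\xi:=m/n\ge3$, and choose an integer $d\ge3$ with $3(d-1)/2\le\xi\le3d/2$. Consider the functions
\[
\lambda(x):=\binom{d-1}2(x-d),\qquad\varphi(x):=\frac{x(x-3)(2x-3)}{27}.
\]
Both equal $(d-1)(d-2)(d-3)/4$ at $x=3(d-1)/2$, and both equal $d(d-1)(d-2)/4$ at $x=3d/2$. Since $\lambda$ is affine and $\varphi$ is convex for $x\ge3/2$, we have $\lambda(\xi)\ge\varphi(\xi)$. By Theorem~\ref{thm:main} and Lemma~\ref{lemma:stress}(1),
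\[
\cro(G)\ge\binom{d-1}2(m-dn)=n\,\lambda(\xi)\ge n\,\varphi(\xi)=\frac{m(m-3n)(2m-3n)}{27\,n^2}.\qedhere
\]
\end{proof}

The standard applications of the Crossing Lemma improve accordingly. We give two, following \cite{Szekely} and \cite{PT}.

\begin{corollary}
\begin{enumerate}
\item The number of incidences between $n$ points and $\ell$ lines in the plane is at most $(27/4)^{1/3}(n\ell)^{2/3}+3n+\ell$.
\item A graph that can be drawn with at most $k$ crossings on each edge has $m\le\bigl(\sqrt{27k/4}+3\bigr)n$.
\end{enumerate}
\end{corollary}

\begin{proof}
For part (1), let $I$ be the number of incidences and join consecutive points along each line. The resulting graph has $m\ge I-\ell$ edges and crossing number at most $\ell^2/2$. If $m\ge3n$, Theorem~\ref{thm:lemma} gives $2(m-3n)^3/(27n^2)\le\ell^2/2$. In either case, $m\le3n+(27/4)^{1/3}(n\ell)^{2/3}$.

For part (2), we have $\cro(G)\le km/2$. If $m\ge3n$, Theorem~\ref{thm:lemma} gives $2m(m-3n)^2/(27n^2)\le km/2$, which is the stated bound.
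\end{proof}

The two leading constants are below $1.89$ and $2.60$. With the Crossing Lemma of \cite{BuKa}, the same arguments give about $2.40$ and $3.71$.

\subsection{Cases of equality}

\begin{proof}[Proof of Theorem~\ref{thm:mohar}]
Take $d=s$ in Corollary~\ref{coro:count}. With $n=2s$ and $m=\binom{2s}2-j$ we have $m-sn+\binom{s+1}2=\binom s2-j$. Hence
\[
\cro(G)\ge\binom{s-1}2\left(\binom s2-j\right)=H(2s)-j\binom{s-1}2 .
\]

For the upper bound we recall the drawings of Mohar \cite{Mohar}. Place $s$ antipodal pairs of points on the sphere, in general position, and join non-antipodal points by shortest arcs. These edges form $\binom s2$ great circles, which produce $6\binom s4$ crossings. A generic half great circle joining an antipodal pair adds $\binom{s-1}2$ crossings with them, and it is shown in \cite{Mohar} that the points and the $s$ half circles can be chosen so that no two half circles meet. Drawing $s-j$ of them gives $K_{2s}$ minus a matching of size $j$, with
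\[
6\binom s4+(s-j)\binom{s-1}2=H(2s)-j\binom{s-1}2
\]
crossings.
\end{proof}

\begin{example}
Equality in Corollary~\ref{coro:count} is not confined to nearly complete graphs. Add to the graph of the dodecahedron the five diagonals of each face. The result has $20$ vertices and $90$ edges, and its natural drawing has $60$ crossings. Corollary~\ref{coro:count} with $d=4$ gives $3\,(90-80+10)=60$.
\end{example}

\end{document}
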